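# MALA does not need a warm start

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\pi\propto e^{-f}$ on $\mathbb R^d$, where $f$ is $m$-strongly convex and $L$-smooth with minimizer $x^*$, and let $\kappa=L/m$. We prove that the Metropolis-adjusted Langevin algorithm (MALA), with one fixed step size and the standard initialization $N(x^*,L^{-1}\mathrm{Id})$, mixes in $\tilde O(\kappa\sqrt d)$ steps. The best previous bound from this start was $\tilde O(\kappa d)$. The rate $\kappa\sqrt d$ was known only from a warm start.

More generally, we determine the minimax mixing time from $N(x^*,\beta L^{-1}\mathrm{Id})$. It is $\tilde\Theta(\kappa\sqrt{d/\beta})$ for $\log(\kappa d)/d\lesssim\beta\le1$. The upper bound extends to non-convex potentials under a log-Sobolev inequality. The main step is a multiscale Fisher-information estimate, which shows that the chain avoids the states where it would get stuck, even when it is far from equilibrium.

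## 1. Introduction

From a state $x$, MALA with step size $h$ proposes
$$y\sim Q(x,\cdot)=N(x-h\nabla f(x),\,2h\,\mathrm{Id}).$$
With $q$ the proposal density, it accepts with probability
$$a(x,y)=\min\{1,e^{\ell(x,y)}\},\qquad \ell(x,y)=\log\frac{\pi(y)q(y,x)}{\pi(x)q(x,y)},$$
and otherwise stays at $x$. Write $P$ for this kernel and $(X_k)$ for the chain. For an initial law $\mu_0$, let $t_{\rm mix}(\varepsilon)$ be the least $N$ with $\mathrm{TV}(\mu_0P^N,\pi)\le\varepsilon$.

Let $\mathcal C(m,L)$ be the class of $f\in C^2(\mathbb R^d)$ with $m\,\mathrm{Id}\preceq\nabla^2f\preceq L\,\mathrm{Id}$. A start is *$M$-warm* if $\mu_0\le M\pi$, and *warm* if $\log M$ is polylogarithmic in $\kappa d$. The standard start $N(x^*,L^{-1}\mathrm{Id})$ is in general only $\kappa^{d/2}$-warm.

### 1.1 Previous results

Diffusion limits for special families of targets predict that MALA started out of equilibrium needs a step size of order $d^{-1/2}$ and about $\sqrt d$ steps [CRR05, KOS18]. Qin and Hobert [QH20] asked whether single-step drift and minorization can certify polynomial convergence of MALA at such step sizes, and proved that it cannot. Other methods have given the following results on $\mathcal C(m,L)$.

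* **Standard start.** Chen, Dwivedi, Wainwright and Yu [CDWY20] proved the bound $\tilde O(\kappa d+\kappa^{3/2}\sqrt d)$. Lee, Shen and Tian [LST20] obtained $\tilde O(\kappa d)$.
* **Warm start.** Chewi et al. [C+21] obtained the dimension dependence $\sqrt d$. Wu, Schmidler and Chen [WSC22] proved the bound $O(\kappa\sqrt d\log^3(\kappa dM/\varepsilon))$ and a matching lower bound up to logarithms.
* **Adversarial start.** For each step size there are a target and an $e^{O(d)}$-warm start that need $\tilde\Omega(\kappa d)$ steps [LST21].
* **Spectral gap.** For $\kappa$ bounded away from $1$, no fixed step size guarantees a gap of larger order than $\max\{\log(\kappa d)/(\kappa d),e^{-cd}\}$ [LST21, Q26]. Qin [Q26] obtained a gap $\tilde\Omega(1/(\kappa\sqrt d))$ by randomizing the step size. The resulting mixing bound still carries a factor $\log M$.
* **Two-stage methods.** Altschuler and Chewi [AC24] reached $\sqrt d$ complexity by running a different algorithm, underdamped Langevin Monte Carlo, to produce a warm start for MALA.

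Chewi et al. asked whether MALA itself mixes in $\mathrm{poly}(\kappa)\,d^{1-\Omega(1)}$ steps from an explicit start; see the formulation in [LST21, §1.1]. Recent work describes the state of knowledge as a dichotomy: $d$ steps from a cold start and $\sqrt d$ from a warm one [W26].

### 1.2 New results

Throughout, $c$ and $C$ denote positive universal constants.

**Theorem 1.** Let $f\in\mathcal C(m,L)$, $\beta\in[1/d,1]$, $\varepsilon\in(0,1/2)$ and $\lambda=\log(e\kappa d/\varepsilon)$. For a suitable universal constant $c_1$, MALA with
$$\mu_0=N(x^*,\beta L^{-1}\mathrm{Id}),\qquad h=\frac{c_1}{L\lambda^2}\sqrt{\frac\beta d}$$
satisfies
$$t_{\rm mix}(\varepsilon)\le C\,\kappa\sqrt{d/\beta}\;\lambda^3 .$$
In particular, from the standard start, $t_{\rm mix}(\varepsilon)\le C\kappa\sqrt d\,\log^3(e\kappa d/\varepsilon)$.

So the standard start achieves the warm-start bound of [WSC22], with the same power of the logarithm. The dependence on $\kappa$, $d$ and $\beta$ is optimal up to logarithms.

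**Theorem 2.** There is a universal $C_0$ with the following property. Let $\kappa\ge200$ and $C_0\log(\kappa d)/d\le\beta\le1$. For every $h>0$ there is $f\in\mathcal C(m,L)$ such that, from $N(x^*,\beta L^{-1}\mathrm{Id})$,
$$t_{\rm mix}(1/4)\ge c\,\kappa\sqrt{\frac{d}{\beta\log(\kappa d)}} .$$
For $\beta=1$, a single Gaussian target works for all $h$.

As $\beta$ decreases from $1$ to about $1/d$, the mixing time passes from $\kappa\sqrt d$ to $\kappa d$. All of these starts have $\log M=\tilde O(d)$. What separates them is the smoothness of the initial law.

Theorem 1 follows from a result that needs no convexity. We say that $\pi$ satisfies LSI($m$) if, for all $\mu$,
$$\mathrm{KL}(\mu\|\pi)\le\frac1{2m}\int\Big|\nabla\log\frac{d\mu}{d\pi}\Big|^2d\mu .$$
This holds when $f\in\mathcal C(m,L)$ [BGL14].

**Theorem 3.** There is a universal $c_0>0$ with the following property. Let $f\in C^2$ satisfy $\|\nabla^2f\|_{\rm op}\le L$, and let $\pi$ satisfy LSI($m$) with $0<m\le L$. Suppose that
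$$\mu_0=\nu*N(0,\beta L^{-1}\mathrm{Id})\quad\text{and}\quad\mu_0\le M\pi$$
for some probability measure $\nu$ and some $\beta\in[1/d,1]$. Put $D=d+\log M$ and let $\Lambda\ge2+\log D$. If
$$Lh\le c_0\min\Big\{\sqrt{\beta/d},\ D^{-1/2}\Lambda^{-3/2}\Big\},\tag{1}$$
then for every $N\ge1$,
$$\mathrm{TV}(\mu_0P^N,\pi)\le\sqrt{\log M}\;e^{-mhN/10}+4(N+1)e^{-\Lambda}.$$

These theorems concern MALA itself, with no laziness, randomization or preliminary phase. They do not claim optimality among all samplers. Other recent algorithms have smaller query complexity; see [B26] and its references.

### 1.3 Outline of the proof

At step size $d^{-1/2}$, MALA can have *traps*, meaning states where the acceptance probability is exponentially small. Traps have small $\pi$-measure, so a warm chain avoids them. For a cold chain that argument is unavailable. We proceed in four steps.

1. The log acceptance ratio at $x$ concentrates around a function $b(x)$. The mean of $b$ under a law is small if the Fisher information of that law is moderate and drops little under a short heat flow (Section 3).
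2. Consider any process that follows the Euler scheme with noise perturbed by $\tilde O(1)$ per step. Its endpoint is close to a mixture of laws with the property in step 1 (Section 4). This is the main estimate.
3. If MALA reached a trap with non-negligible probability, then its accepted moves, *conditioned on reaching the trap*, would form such a process. Steps 1 and 2 then give a contradiction (Section 5).
4. Away from traps, $P$ nearly dominates a constant multiple of the exact Langevin kernel. It therefore inherits entropy contraction (Section 6).

## 2. Conventions and standard tools

By rescaling space, **we assume $L=1$**. We write $s=2h$, $\gamma_t=N(0,t\,\mathrm{Id})$ and $f_t=f*\gamma_t$. The letter $Z$ denotes an independent standard Gaussian vector. For random vectors, $\|Y\|_p=(\mathbb E|Y|^p)^{1/p}$ and $\|Y\|=\|Y\|_2$. The notation $A\lesssim B$ means $A\le CB$.

For a law with density $p$, the Fisher information is $I=\int|\nabla\log p|^2p$. It is $+\infty$ if the law has no weakly differentiable density. For $Y\in L^2$, $t\ge0$ and a random vector $S$ (the *side information*), put
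$$I_t(Y)=I(\mathrm{Law}(Y)*\gamma_t),\qquad I_t(Y|S)=\mathbb E\,I(\mathrm{Law}(Y|S)*\gamma_t).$$

We use the following published facts.

**(F1)** [V00] The function $t\mapsto I_t(Y)$ is nonincreasing on $[0,\infty)$ and finite for $t>0$. If $p_t$ is the density of $Y+\sqrt tZ$, then for $t>0$,
$$-\frac{d}{dt}I_t(Y)=\int\|\nabla^2\log p_t\|_{\rm HS}^2\,p_t .$$

**(F2)** [AGS08, Theorem 4.0.4 and Chapter 11] For $\mu,\nu$ with finite second moments and $t>0$,
$$I(\mu*\gamma_t)\le I(\nu)+4W_2^2(\mu,\nu)/t^2 .$$

The coefficient $1$ in front of $I(\nu)$ is essential for us, so we recall its source. Let $H(p)=\int p\log p$ and $\mu_r=\mu*\gamma_{2r}$. The regularization estimate for the gradient flow of $H$ [MS20, Theorem 3.5] reads
$$\tfrac12W_2^2(\mu_r,\nu)+r\big(H(\mu_r)-H(\nu)\big)+\tfrac{r^2}2I(\mu_r)\le\tfrac12W_2^2(\mu,\nu).$$
The HWI inequality gives $r(H(\nu)-H(\mu_r))\le\frac12W_2^2(\mu_r,\nu)+\frac{r^2}2I(\nu)$. Add the two inequalities and take $r=t/2$.

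**(F3)** [T96] $W_2^2(\mu,\gamma_1)\le2\,\mathrm{KL}(\mu\|\gamma_1)$.

**(F4)** [P86] For $p\ge2$ and $F\in C^1$, $\|F(Z)-\mathbb EF(Z)\|_p\lesssim\sqrt p\,\|\nabla F(Z)\|_p$. Also $\|Z\|_p\lesssim\sqrt{d+p}$.

**(F5)** [BGL14] Let $R$ be the time-$h$ kernel of the diffusion $d\xi_t=-\nabla f(\xi_t)dt+\sqrt2\,dB_t$. It is $\pi$-reversible. Under LSI($m$), the measure $\pi$ has finite second moment and $\mathrm{KL}(\mu R\|\pi)\le e^{-2mh}\mathrm{KL}(\mu\|\pi)$.

## 3. The log acceptance ratio

In this section $h\le1/2$. Define
$$b(x)=f(x)-f_s(x)+h\,\Delta f_s(x-h\nabla f(x)),\qquad b_0(x)=f(x)-f_s(x)+h\,\Delta f_s(x).$$

For a vector $g$ and a matrix $A$ with $\|A\|_{\rm op}\le1$, Gaussian integration by parts gives
$$\Big|\sum_{i,j,k}\partial_{ijk}f_s(x)\,g_iA_{jk}\Big|=s^{-1/2}\big|\mathbb E\langle\nabla^2f(x+\sqrt sZ)g,AZ\rangle\big|\le|g|\sqrt{d/s}.\tag{2}$$
Taking $A=\mathrm{Id}$ shows that $\Delta f_s$ is $\sqrt{d/s}$-Lipschitz. Since $|\nabla f-\nabla f_s|\le\sqrt{sd}$, we get
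$$\mathrm{Lip}(b)\le2\sqrt{sd}.\tag{3}$$

**Lemma 4.** Fix $x$, and let $g=\nabla f(x)$ and $y=x-hg+\sqrt sZ$. Then
$$|\mathbb E\,\ell(x,y)-b(x)|\lesssim s^2(d+|g|^2).$$
Moreover, for $p\ge2$ and $\Theta=d+p+|g|^2$,
$$\|\ell(x,y)-b(x)\|_p\lesssim s\sqrt{p\Theta}+s^2\Theta .$$

*Proof.* Expanding the Gaussian densities gives
$$\ell(x,y)=f(x)-f(y)+\tfrac12\langle y-x,\nabla f(x)+\nabla f(y)\rangle+\tfrac h4\big(|\nabla f(x)|^2-|\nabla f(y)|^2\big).\tag{4}$$
Put $\psi(w)=f(w)-f(x)-\langle g,w-x\rangle$, so that $|\nabla\psi(w)|\le|w-x|$. Then (4) becomes
$$\ell=-\psi(y)-h\langle g,\nabla\psi(y)\rangle+\tfrac{\sqrt s}2\langle Z,\nabla\psi(y)\rangle-\tfrac h4|\nabla\psi(y)|^2 .$$
Define
$$F(Z)=-\psi(x+\sqrt sZ)+\tfrac{\sqrt s}2\langle Z,\nabla\psi(y)\rangle .$$
Since $y+hg=x+\sqrt sZ$, Taylor's theorem gives
$$|\ell-F(Z)|\le\tfrac12h^2|g|^2+\tfrac h4|y-x|^2\lesssim s^2(|g|^2+|Z|^2).$$
Gaussian integration by parts gives $\mathbb EF(Z)=b(x)$. Finally, $|\nabla F(Z)|\le2s|Z|+\frac12h\sqrt s\,|g|$. Both claims now follow, using (F4) for the second. ∎

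**Lemma 5.** Let $Y\in L^2$ with $I_0(Y|S)<\infty$. Then
$$|\mathbb E\,b(Y)|\lesssim s^{3/2}\sqrt{d\,\big(I_0(Y|S)-I_s(Y|S)\big)}+s^2\big(I_0(Y|S)+d+\|\nabla f(Y)\|^2\big).$$

*Proof.* By conditioning and Jensen's inequality, we may assume there is no side information.

Let $\chi(t)=\mathbb E\,\Delta f_t(Y)$. Since $\partial_tf_t=\frac12\Delta f_t$,
$$\mathbb E\,b_0(Y)=\frac12\int_0^s\big(\chi(s)-\chi(t)\big)\,dt.\tag{5}$$
For $t>0$ we have $\Delta^2f_t=\sum_{i,j}\partial_{ij}f*\partial_{ij}\gamma_t$. Therefore
$$2\chi'(t)=\int\langle\nabla^2f,\nabla^2p_t\rangle=\int\big\langle\nabla^2f,\ \nabla^2\log p_t+(\nabla\log p_t)^{\otimes2}\big\rangle\,p_t .$$
By (F1) and Cauchy–Schwarz, $2|\chi'(t)|\le\sqrt{d\,|\partial_tI_t(Y)|}+I_0(Y)$. Integrating, for $0<t\le s$,
$$2|\chi(s)-\chi(t)|\le\sqrt{sd\,(I_0(Y)-I_s(Y))}+sI_0(Y).$$
With (5), this bounds $\mathbb E\,b_0(Y)$ as required.

It remains to prove
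$$|\mathbb E(b-b_0)(Y)|\le h^2\Big(d+\big(\sqrt{I_0(Y)}+\sqrt d\big)\|\nabla f(Y)\|\Big).\tag{6}$$
Write $g=\nabla f(y)$ and $y_\theta=y-\theta g$. Then
$$(b-b_0)(y)=-h\int_0^h\langle g,\nabla\Delta f_s(y_\theta)\rangle\,d\theta .$$
The vector field $V_\theta(y)=\nabla^2f_s(y_\theta)g$ satisfies $|V_\theta|\le|g|$ and
$$\operatorname{div}V_\theta(y)=\langle g,\nabla\Delta f_s(y_\theta)\rangle+\langle\nabla^2f_s(y_\theta),\nabla^2f(y)\rangle-\theta\sum_{i,j,k}\partial_{ijk}f_s(y_\theta)\,g_i\,\partial_{jk}f(y).$$
The second term is at most $d$ in absolute value. By (2), the third is at most $\sqrt d\,|g|$. Both $V_\theta$ and its divergence grow at most linearly, so integration by parts gives
$$|\mathbb E\operatorname{div}V_\theta(Y)|\le\sqrt{I_0(Y)}\,\|\nabla f(Y)\|.$$
This proves (6), and the lemma follows. ∎

## 4. The multiscale estimate

The first lemma shows that Fisher information is stable under near-identity maps and small $L^2$ errors, provided we add a little noise. The errors may depend on everything else.

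**Lemma 6.** Let $T:\mathbb R^d\to\mathbb R^d$ be $C^1$ with $\|\nabla T-\mathrm{Id}\|_{\rm op}\le\eta$. Let $Y,Y'\in L^2$ satisfy $\|Y'-T(Y)\|\le w$. Then for any side information $S$, any $t\ge0$ and any $\sigma>0$,
$$I_{t+\sigma}(Y'|S)\le I_t(Y|S)+\frac{2\eta^2d}\sigma+\frac{16\,(w+\eta\sqrt{td})^2}{\sigma^2}.$$

*Proof.* First take $t=0$, with no side information and $I_0(Y)<\infty$. We adapt the usual proof of Stam's inequality.

Let $\rho$ be the score (the gradient of the log density) of $Y$, and put $W=T(Y)+\sqrt rZ$. For $\phi\in C_c^\infty$, integration by parts in $Y$ and in $Z$ gives, respectively,
$$\mathbb E[\nabla T(Y)^{\top}\nabla\phi(W)]=-\mathbb E[\phi(W)\rho(Y)],$$
$$\mathbb E[(\mathrm{Id}-\nabla T(Y))^{\top}\nabla\phi(W)]=r^{-1/2}\,\mathbb E[\phi(W)(\mathrm{Id}-\nabla T(Y))^{\top}Z].$$
Adding these shows that the score of $W$ is
$$\mathbb E\big[\rho(Y)-r^{-1/2}(\mathrm{Id}-\nabla T(Y))^{\top}Z\ \big|\ W\big].$$
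The two terms inside the conditional expectation are orthogonal in $L^2$. Hence
$$I_r(T(Y))\le I_0(Y)+\eta^2d/r.$$
Take $r=\sigma/2$. Apply (F2), with noise variance $r$, to $\mu=\mathrm{Law}(Y')*\gamma_r$ and $\nu=\mathrm{Law}(T(Y))*\gamma_r$. This gives
$$I_\sigma(Y')\le I_0(Y)+2\eta^2d/\sigma+16\,\mathbb E|Y'-T(Y)|^2/\sigma^2 .$$
Applying this conditionally on $S$ and averaging proves the case $t=0$.

For $t>0$, apply the case $t=0$ to $Y+\sqrt tZ$ and $Y'+\sqrt tZ$, using
$$|T(Y+\sqrt tZ)-T(Y)-\sqrt tZ|\le\eta\sqrt t\,|Z|. \qquad∎$$

Now let $0<\beta\le1$ and $s\le\beta/16$. Define
$$J=\max\{j\in\mathbb Z:2^{j+2}s\le\beta/2\}\ge1,\qquad n=2^{J+2}-2.\tag{7}$$
Thus $ns\le\beta/2$ and $J\le\log_2(1/s)$.

**Proposition 7.** Let $x_0,\dots,x_n\in L^2$ be adapted to a filtration $(\mathcal F_i)$. Suppose that
$$x_i=x_{i-1}-h_i\nabla f(x_{i-1})+\sqrt s\,(Z_i+u_i),\qquad1\le i\le n,$$
where:

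* each $h_i\in[0,h]$ is deterministic;
* $Z_i\sim\gamma_1$ is $\mathcal F_i$-measurable and independent of $\mathcal F_{i-1}$;
* $\mathbb E|u_i|^2\le U$.

Then
$$|\mathbb E\,b(x_n)|\lesssim\frac{s^2d}\beta+J^2s^2\big(d+\|\nabla f(x_n)\|^2\big)+Js\sqrt{Ud}+J^3sU .$$

No independence or smoothness is assumed of the perturbations $u_i$.

*Proof.* Put $\Gamma=d+\|\nabla f(x_n)\|^2+U/s$.

**Step 1: dyadic blocks.** Let $g_*=\max_i\|\nabla f(x_i)\|$. Over $r$ consecutive steps, with $v=rs\le1/2$,
$$\|x_{i+r}-x_i\|\le\tfrac v2g_*+\sqrt{vd}+v\sqrt{U/s}.$$
Since $\nabla f$ is $1$-Lipschitz, it follows that $g_*\le\|\nabla f(x_n)\|+g_*/4+\sqrt d+\sqrt{U/s}$. Hence $g_*\lesssim\sqrt\Gamma$, and
$$\|x_{i+r}-x_i\|\lesssim\sqrt{v\Gamma}.\tag{8}$$

Let $k_j=n+2-2^{j+1}$, so that $k_{J+1}=0$ and $k_0=n$. For $0\le j\le J$, *block $j$* consists of the $2^{j+1}$ steps $k_{j+1}<i\le k_j$. The blocks get shorter as time approaches $n$. With sums taken over block $j$, define
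$$v_j=2^{j+1}s,\qquad T_j(x)=x-\Big(\sum h_i\Big)\nabla f(x),\qquad B_j=\sqrt s\sum Z_i,\qquad Y_j=T_j(x_{k_{j+1}})+B_j .$$
Then $B_j\sim\gamma_{v_j}$ is independent of $\mathcal F_{k_{j+1}}$.

We have $\sum h_i\le v_j/2\le1/8$. So $T_j$ is a $C^1$ diffeomorphism, and both $\nabla T_j$ and $\nabla(T_j^{-1})$ are within $v_j$ of the identity in operator norm.

The difference $x_{k_j}-Y_j$ comes from freezing the drift and from dropping the $u_i$. By (8), $w_j:=\|x_{k_j}-Y_j\|$ satisfies
$$w_j^2\lesssim v_j^2\,(v_j\Gamma+U/s).\tag{9}$$

**Step 2: choosing side information.** Put
$$\sigma_j=2^js/J,\qquad\tau_j=2^js\,(1+j/J).$$
Then $\tau_0=s$, and for $0\le j<J$,
$$\tau_{j+1}=2\tau_j+2\sigma_j,\qquad\sigma_j+\tau_j\le v_j.\tag{10}$$

We construct side information $S_J,S_{J-1},\dots,S_0$ in turn. Each $S_j$ will be a function of $\mathcal F_{k_j}$-measurable variables and of auxiliary Gaussians independent of $\mathcal F_n$. We track
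$$A_j=I_0(Y_j|S_j),\qquad\delta_j=I_0(Y_j|S_j)-I_{\tau_j}(Y_j|S_j).$$

Start with $S_J=x_0$. Given $S_J$, the vector $Y_J$ is Gaussian with covariance $v_J\mathrm{Id}$, and $v_J>\beta/8$. Therefore
$$\delta_J\le A_J\le8d/\beta.$$

Suppose $S_{j+1}$ has been constructed. Let
$$V=T_j(x_{k_{j+1}}),\qquad\Phi(t)=I_t(V|S_{j+1}).$$
We have $\|V-T_j(Y_{j+1})\|\le2w_{j+1}$ and $\|Y_{j+1}-T_j^{-1}(V)\|=w_{j+1}$. Apply Lemma 6 twice with $\sigma=\sigma_j$: first with the map $T_j$ and $t=0$, then with the map $T_j^{-1}$ and $t=\sigma_j+2\tau_j$. By (10), this yields
$$\Phi(\sigma_j)\le I_0(Y_{j+1}|S_{j+1})+e_j,\qquad I_{\tau_{j+1}}(Y_{j+1}|S_{j+1})\le\Phi(\sigma_j+2\tau_j)+e_j .$$
Here, by (9) and $\sigma_j=v_j/(2J)$,
$$e_j\lesssim\frac{v_j^2d}{\sigma_j}+\frac{w_{j+1}^2+v_j^3d}{\sigma_j^2}\lesssim J^2(v_j\Gamma+U/s).\tag{11}$$

So the nonincreasing function $\Phi$ drops by at most $\delta_{j+1}+2e_j$ on the interval $[\sigma_j,\sigma_j+2\tau_j]$. On one of the two halves of this interval it drops by at most half as much. That is, there is a deterministic $t_j\in\{\sigma_j,\sigma_j+\tau_j\}$ with
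$$\Phi(t_j)-\Phi(t_j+\tau_j)\le\tfrac12\delta_{j+1}+e_j .$$

By (10), $t_j\le v_j$. Using a fresh auxiliary Gaussian, split $B_j=B_j'+B_j''$ into independent vectors with laws $\gamma_{t_j}$ and $\gamma_{v_j-t_j}$. The pair $(B_j',B_j'')$ is independent of $(V,S_{j+1})$. Set
$$S_j=(S_{j+1},B_j'').$$
Fisher information is translation invariant, so $I_t(Y_j|S_j)=\Phi(t_j+t)$ for all $t\ge0$. We obtain
$$A_j\le A_{j+1}+e_j,\qquad\delta_j\le\tfrac12\delta_{j+1}+e_j.\tag{12}$$

**Step 3: summing over scales.** We have $\sum_jv_j\le1/2$, $2^{-j}v_j=2s$ and $2^{-J}\le16s/\beta$. Iterating (12) and using (11) gives
$$A_0\lesssim\frac d\beta+J^2\Gamma+\frac{J^3U}s,\qquad\delta_0\le2^{-J}\delta_J+\sum_{j<J}2^{-j}e_j\lesssim\frac{sd}{\beta^2}+J^3s\Gamma+\frac{J^2U}s .$$
Also $\|\nabla f(Y_0)\|\le\|\nabla f(x_n)\|+w_0\lesssim\sqrt\Gamma$. Since $\tau_0=s$, Lemma 5 applied to $(Y_0,S_0)$ gives
$$|\mathbb E\,b(Y_0)|\lesssim s^2d/\beta+J^2s^2\Gamma+Js\sqrt{Ud}+J^3sU .$$
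Finally, by (3) and (9),
$$|\mathbb E\,b(x_n)-\mathbb E\,b(Y_0)|\le2\sqrt{sd}\,w_0\lesssim s^2\Gamma+s\sqrt{Ud}.$$
Substituting the definition of $\Gamma$ completes the proof. ∎

## 5. MALA avoids traps

In Sections 5 and 6 we assume the hypotheses of Theorem 3, with $c_0$ sufficiently small. Since $\beta\ge1/d$, condition (1) implies
$$s\le\beta/16,\qquad s^2\Lambda(D+\Lambda)\lesssim c_0^2.\tag{13}$$
Define the good set
$$G=\{x:\ |\nabla f(x)|^2\le4(D+\Lambda),\ \ |b(x)|\le1/2\}.$$

Let $x\in G$. By (13) and Lemma 4 with $p=\Lambda$, we have $\|\ell-b(x)\|_\Lambda\le1/(2e)$. Markov's inequality gives
$$Q\big(x,\{y:|\ell(x,y)|>1\}\big)\le e^{-\Lambda}\qquad(x\in G).\tag{14}$$
In particular, the acceptance probability $\bar a(x)=\int a(x,y)Q(x,dy)$ is at least $e^{-1}(1-e^{-2})>1/4$ on $G$.

**Proposition 8.** For every $N$,
$$\mathbb P(X_k\notin G\text{ for some }0\le k\le N)\le3(N+1)e^{-\Lambda}.$$

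*Proof.* **Step 1: the gradient.** We use the known fact that $\nabla f$ is sub-Gaussian under $\pi$. Indeed, $f(x-v)\le f(x)-\langle v,\nabla f(x)\rangle+|v|^2/2$. Integrating $e^{-f(x-v)}$ over $x$ therefore gives $\mathbb E_\pi e^{\langle v,\nabla f\rangle}\le e^{|v|^2/2}$. Averaging over $v\sim\gamma_{1/2}$ gives $\mathbb E_\pi e^{|\nabla f|^2/4}\le2^{d/2}$.

Since $\mu_0P^k\le M\pi$ for every $k$,
$$\mathbb P\big(|\nabla f(X_k)|^2>4(D+\Lambda)\big)\le M2^{d/2}e^{-D-\Lambda}\le e^{-\Lambda}.\tag{15}$$

**Step 2: the accepted moves.** Let $\hat X_k$ be the state after $k$ accepted proposals. This is well defined because $\bar a>0$ everywhere. It is a Markov chain with kernel
$$\hat P(x,dy)=a(x,y)Q(x,dy)/\bar a(x),$$
and $\hat P(x,\cdot)\le4Q(x,\cdot)$ for $x\in G$. For $k\ge0$ define the events
$$E_k^\pm=\big\{\hat X_0,\dots,\hat X_{k-1}\in G,\ \ |\nabla f(\hat X_k)|^2\le4(D+\Lambda),\ \ \pm b(\hat X_k)>1/2\big\}.$$
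If MALA leaves $G$ by time $N$, then for some $k\le N$ either the event in (15) occurs or one of $E_k^\pm$ occurs. So it suffices to prove $\mathbb P(E_k^\pm)\le e^{-\Lambda}$.

Let $n$ be as in (7). Since $\mu_0=(\nu*\gamma_{\beta-ns})*\gamma_{ns}$, we can extend the Markov chain to negative times. Let $\hat X_{-n}\sim\nu*\gamma_{\beta-ns}$, and let the next $n$ increments be independent with law $\gamma_s$. These variables are in $L^2$, because $\mu_0\le M\pi$ has finite second moment.

Put $h_i=0$ for $i\le0$ and $h_i=h$ for $i\ge1$. Define
$$\xi_i=s^{-1/2}\big(\hat X_i-\hat X_{i-1}+h_i\nabla f(\hat X_{i-1})\big).$$

**Step 3: conditioning on a trap.** Suppose that $E$, one of the events $E_k^\pm$, has $\mathbb P(E)>e^{-\Lambda}$. Let $\mathbb P'=\mathbb P(\cdot\,|E)$, viewed as a law on paths $(\hat X_{-n},\dots,\hat X_k)$. Then $\mathrm{KL}(\mathbb P'\|\mathbb P)\le\Lambda$.

For $-n<i\le k$, let $\vartheta_i$ and $\vartheta_i'$ be the conditional laws of $\xi_i$ given $(\hat X_j)_{j<i}$ under $\mathbb P$ and $\mathbb P'$. The chain rule gives $\mathbb E'\,\mathrm{KL}(\vartheta_i'\|\vartheta_i)\le\Lambda$.

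Moreover, $\vartheta_i\le4\gamma_1$ holds $\mathbb P'$-almost surely. For $i\le0$ this is because $\vartheta_i=\gamma_1$. For $i\ge1$ it is because $\hat X_{i-1}\in G$ on $E$. So by (F3),
$$\mathbb E'\,W_2^2(\vartheta_i',\gamma_1)\le2(\Lambda+\log4)\le4\Lambda .$$

We now use the sequential coupling of Marton and Talagrand (see [T96]). Choose an optimal coupling of $\vartheta_i'$ and $\gamma_1$, measurably in the past [V09, Corollary 5.22]. Using fresh randomness, draw $Z_i$ from this coupling given $\xi_i$.

Let $\mathcal F_i$ be generated by all $\hat X_j$ and $Z_j$ with $j\le i$. The variables $(Z_j)_{j<i}$ depend only on $(\hat X_j)_{j<i}$ and on independent randomness. Hence, under $\mathbb P'$, the pair $(\xi_i,Z_i)$ has the chosen coupling as its conditional law given $\mathcal F_{i-1}$. Thus $Z_i\sim\gamma_1$ is independent of $\mathcal F_{i-1}$, and $u_i=\xi_i-Z_i$ satisfies $\mathbb E'|u_i|^2\le4\Lambda$. By induction on $i$, every $\hat X_i$ is in $L^2(\mathbb P')$.

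**Step 4: the contradiction.** Proposition 7 applies under $\mathbb P'$ to $\hat X_{k-n},\dots,\hat X_k$, with $U=4\Lambda$. On $E$ we have $d+|\nabla f(\hat X_k)|^2\lesssim D\Lambda$. Therefore
$$|\mathbb E'\,b(\hat X_k)|\lesssim s^2d/\beta+J^2s^2D\Lambda+Js\sqrt{D\Lambda}+J^3s\Lambda .$$

By (1), the first term is at most $4c_0^2$. For the others, write $s=\theta D^{-1/2}\Lambda^{-3/2}$ with $\theta\le2c_0$. They equal
$$(\theta J/\Lambda)^2,\qquad\theta J/\Lambda,\qquad\theta J^3/\sqrt{D\Lambda}.$$
We have $J\le\log_2(1/s)\lesssim\log(1/\theta)\log(D\Lambda)$ and $\log(D\Lambda)\le2\Lambda$. So each of these three terms is $\lesssim\theta\log^3(1/\theta)$.

For small $c_0$ we conclude that $|\mathbb E'\,b(\hat X_k)|\le1/4$. This contradicts the fact that $\pm b(\hat X_k)>1/2$ on $E$. ∎

## 6. From acceptance to mixing

Let $r(x,y)$ be the density of the diffusion kernel $R$ in (F5). Put $\alpha=e^{-2}$ and $\zeta=e^{-\Lambda}$. The idea of comparing the MALA proposal with $R$ through Girsanov's theorem is taken from [C+21].

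**Lemma 9.** For $x\in G$,
$$\int\big(\alpha\,r(x,y)-q(x,y)a(x,y)\big)_+\,dy\le\zeta.$$

*Proof.* Start the diffusion $(\xi_t)$ at $x$, and let $g=\nabla f(x)$. Define
$$\mathcal M_t=2^{-1/2}\int_0^t\langle\nabla f(\xi_u)-g,\,dB_u\rangle .$$
Since the drift is Lipschitz, Girsanov's theorem applies. Reweighting by $\exp(\mathcal M_h-\frac12\langle\mathcal M\rangle_h)$ gives $\xi_h$ the law $Q(x,\cdot)$. Consequently
$$\int(r-eq)_+\,dy\le\mathbb P\big(-\mathcal M_h+\tfrac12\langle\mathcal M\rangle_h>1\big).$$

By Grönwall's inequality,
$$\sup_{t\le h}|\xi_t-x|\le e^h\big(h|g|+\sqrt2\sup_{t\le h}|B_t|\big).$$
Doob's inequality for $\exp(|B_t|^2/(4h))$ shows that $\sup_{t\le h}|B_t|^2\le4h(d+\Lambda)$ with probability at least $1-\zeta$. On that event, (13) gives
$$\langle\mathcal M\rangle_h\le Ch^2(D+\Lambda)\le1/(8\Lambda).$$
The exponential martingale inequality gives
$$\mathbb P\big(-\mathcal M_h>1/2,\ \langle\mathcal M\rangle_h\le1/(8\Lambda)\big)\le\zeta.$$
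Hence $\int(r-eq)_+\,dy\le2\zeta$.

Finally, $(\alpha r-qa)_+\le\alpha(r-eq)_++q\,(e^{-1}-a)_+$. By (14), the integral of the right side is at most $(2e^{-2}+e^{-1})\zeta\le\zeta$. ∎

### Proof of Theorem 3

Let
$$K(x,dy)=\min\{\alpha r(x,y),\,q(x,y)a(x,y)\}\,dy.$$
This kernel is $\pi$-reversible, and it satisfies $K\le P$ and $K\le\alpha R$. By Lemma 9, $K(x,\mathbb R^d)\ge\alpha-\zeta$ for $x\in G$. Therefore
$$\frac{1_G(x)\,(P-K)(x,dy)\,1_G(y)}{1-\alpha+\zeta}$$
is a $\pi$-reversible sub-Markov kernel. Put its missing mass on the diagonal, and call the resulting $\pi$-reversible Markov kernel $R'$. Define the Markov kernel
$$\tilde P=\frac{\alpha R+(1-\alpha+\zeta)R'}{1+\zeta}.$$

By (F5), convexity of relative entropy, and data processing for $R'$,
$$\mathrm{KL}(\mu\tilde P\|\pi)\le\Big(1-\frac{\alpha(1-e^{-2mh})}{1+\zeta}\Big)\mathrm{KL}(\mu\|\pi)\le e^{-mh/5}\,\mathrm{KL}(\mu\|\pi).$$
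Here we used $\zeta\le e^{-2}$ and $mh\le1/32$. Since $\mathrm{KL}(\mu_0\|\pi)\le\log M$, Pinsker's inequality gives
$$\mathrm{TV}(\mu_0\tilde P^N,\pi)\le\sqrt{\log M}\,e^{-mhN/10}.$$

By construction, the killed kernel $P_G(x,dy)=1_G(x)P(x,dy)1_G(y)$ satisfies $P_G\le(1+\zeta)\tilde P$. Since $(1+\zeta)^{-N}\ge1-N\zeta$, every measurable set $A$ satisfies
$$\mu_0P_G^N(A)\le\mu_0\tilde P^N(A)+N\zeta.$$
By Proposition 8,
$$\mu_0P^N(A)\le\mu_0P_G^N(A)+3(N+1)\zeta.$$
Combining the last three displays proves the theorem. ∎

### Proof of Theorem 1

We have $\frac m2|x-x^*|^2\le f(x)-f(x^*)\le\frac12|x-x^*|^2$ and $\beta\le1$. Hence $\mu_0\le M\pi$ with $M=(\kappa/\beta)^{d/2}$, and so $D\le d\lambda$.

Take $\Lambda=K\lambda$ for a constant $K\ge4$, and put $c_1=c_0K^{-3/2}$. Then $\Lambda\ge2+\log D$, and (1) holds. Let $N=\lceil30\lambda/(mh)\rceil$.

The first term in Theorem 3 is at most $\sqrt{d\lambda}\,e^{-3\lambda}\le e^{-\lambda}$. Since $\beta\ge1/d$, we have $N\lesssim K^{3/2}\kappa d\lambda^3\le K^{3/2}e^{4\lambda}$. So the second term is at most $e^{-\lambda}$ if $K$ is a large universal constant. The total is at most $2e^{-\lambda}\le\varepsilon$. ∎

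**Remark.** The exact minimizer is not needed. If $|x_0-x^*|^2\le d/L$, then $N(x_0,(2L)^{-1}\mathrm{Id})$ is $e^d(2\kappa)^{d/2}$-warm. Theorem 3 then gives the same $\tilde O(\kappa\sqrt d)$ bound.

## 7. Proof of Theorem 2

Recall that $L=1$ and $m=1/\kappa$. We use potentials
$$f(x)=\tfrac m2x_1^2+\sum_{i=2}^d\varphi(x_i),$$
where $\varphi$ is one of
$$\varphi_1(x)=\frac{x^2}4,\qquad\varphi_2(x)=\frac{x^2}4+\frac\beta4\Big(1-\cos\frac x{\sqrt\beta}\Big).$$
Both choices lie in $\mathcal C(m,1)$ and have $x^*=0$. Cosine perturbations were used for lower bounds in [C+21, LST21, WSC22].

The log acceptance ratio splits over coordinates as $\ell=\sum_i\ell_i(x_i,y_i)$. Let $A=\{|x_1|\ge\sqrt\kappa/2\}$. Then $\pi(A)>0.6$ and $\mu_0(A)\le4/\kappa\le0.02$.

Put $\lambda_0=\log(\kappa d)$ and $h_*=K\sqrt{\lambda_0/d}$. We choose three universal constants in order: $\beta_0$ small, then $K$ large, then $C_0$ much larger than $K^2$. In particular $h_*^2\le h_*^2/\beta\le K^2/C_0$ is small, and $d\ge2$.

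**Small steps.** Let $h\le h_*$. By (4), $\ell_1=\frac{hm^2}4(x_1^2-y_1^2)$. So, given the current state and the other proposed coordinates, the acceptance probability is nonincreasing in $y_1^2$. Also $\mathbb E[y_1^2-x_1^2\,|\,x]\le2h$. Chebyshev's association inequality therefore gives
$$\mathbb E[a(x,y)(y_1^2-x_1^2)\,|\,x]\le2h.$$
Hence $\mathbb EX_{N,1}^2\le1+2hN$, and $\mu_0P^N(A)\le0.1$ for $N\le\kappa/(100h)$. Thus
$$t_{\rm mix}(1/4)\ge\kappa/(100h).$$
This proves the theorem when $h\le\sqrt\beta\,h_*$. It also does so when $h\le h_*$ and $\beta\ge\beta_0$.

**Reduction for the other cases.** Let $x\sim\mu_0$ and $y=x-h\nabla f(x)+\sqrt{2h}\,Z$. It suffices to show that
$$\mathbb E\,a(x,y)\le2(\kappa d)^{-2}.\tag{16}$$
Indeed, the chain then moves within $\kappa d$ steps with probability at most $2/(\kappa d)$. This gives $t_{\rm mix}(1/4)\ge\kappa d$, which implies the claimed bound.

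Dropping the nonpositive terms in the definition of $\ell_1$ gives $\ell_1\le(x_1^2+Z_1^2)/2$. So $\mathbb Ee^{t\ell_1}\le2$ for $0\le t\le1/2$. Since $a\le e^{t\ell}$, for such $t$ we have
$$\mathbb E\,a(x,y)\le2\big(\mathbb Ee^{t\ell_2}\big)^{d-1}.\tag{17}$$

**Large steps: $h\ge h_*$.** Take $\varphi=\varphi_1$. Then
$$\ell_2=\tfrac h{16}(x_2^2-y_2^2),\qquad y_2=(1-h/2)x_2+\sqrt{2h}\,Z_2.$$
The covariance matrix of $(x_2,y_2)$ has determinant $2h\beta$, and $\operatorname{Var}y_2-\operatorname{Var}x_2\ge h$. For $0\le\theta\le1/8$, a Gaussian integral gives
$$\mathbb Ee^{\theta(x_2^2-y_2^2)}=\big(1+2\theta(\operatorname{Var}y_2-\operatorname{Var}x_2)-8\theta^2h\beta\big)^{-1/2}\le(1+\theta h)^{-1/2}.$$
Take $t=\min\{1/2,1/h\}$ and $\theta=th/16$. Then (17) gives $\mathbb E\,a\le2\exp(-cd\min\{h^2,1\})$. This implies (16) for large $K$.

These two cases already cover $\beta=1$, and they use only the Gaussian target.

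**Intermediate steps: $\beta<\beta_0$ and $\sqrt\beta\,h_*\le h\le h_*$.** Take $\varphi=\varphi_2$, and put $\omega=\min\{h^2/\beta,\beta\}$. Apply Section 3 in dimension one, with $Y\sim N(0,\beta)$. Here
$$\chi(t)=\tfrac12+\tfrac14e^{-1/2}e^{-t/(2\beta)}.$$
By (5),
$$\mathbb E\,b_0(Y)=-\frac\beta{4\sqrt e}\Big(1-e^{-h/\beta}(1+h/\beta)\Big)\le-c\,\omega .$$
We have $I_0(Y)=1/\beta$ and $\|\varphi'(Y)\|\le\sqrt\beta$. So (6) and Lemma 4 give $\mathbb E\,\ell_2\le-c\,\omega+Ch^2$.

By (4), $|\ell_2|\lesssim h(x_2^2+Z_2^2)$. Since $h$ is small, a Taylor expansion gives
$$\mathbb Ee^{\ell_2/2}\le1-c\,\omega+Ch^2.$$
The ratio $h^2/\omega=\max\{\beta,h^2/\beta\}$ is at most $\max\{\beta_0,K^2/C_0\}$. So the term $Ch^2$ can be absorbed, and $\mathbb Ee^{\ell_2/2}\le1-c\,\omega/2$.

Finally, $d\omega\ge\min\{K^2,C_0\}\lambda_0=K^2\lambda_0$. Hence (17) implies (16) for large $K$. ∎
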